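\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,booktabs,enumitem,fullpage}
\usepackage[parfill]{parskip}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\top}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\Aff}{\mathcal{A}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Kry}{\mathcal{K}}
\newcommand{\zs}{z^{\star}}
\newcommand{\ps}{\pi^{\star}}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\err}{err}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}
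\title{Linear Programming at the Cost of Conjugate Gradients\\ using Restarts and Rescaling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The conjugate gradient method solves any sparse $n\times n$ linear system in $O(n^2)$ arithmetic operations. We show that, up to logarithmic factors, the same holds for linear programming (LP). We give a randomized restarted primal-dual method that solves an LP with $m$ constraints and $n$ variables to accuracy $\epsilon$ using $\tO(m\log(1/\epsilon))$ matrix-vector products, $\tO(n^2\log(1/\epsilon))$ further operations, and $\tO(n^{3/2})$ storage. The size of the data and of the solution enter only through a logarithm, no sharpness constant appears, and fast matrix multiplication is not used. For sparse problems with $m=\Theta(n)$, this improves on the bounds known for interior-point methods, whatever the value of the matrix multiplication exponent $\omega$. The main step shows that $\tO(\sqrt n)$ linear solves with \emph{one fixed matrix} reduce the duality gap by a constant factor. The restart scheme also solves dense problems in $n^{\omega+o(1)}\log(1/\epsilon)$ operations, even if $\omega=2$. Like the bound for conjugate gradients, our bounds count operations in exact arithmetic.
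\end{abstract}

\section{Introduction}

Consider a linear program (LP) in standard form and its dual,
\begin{equation}\label{eq:lp}
\min\{c^\T x : Ax=b,\ x\ge 0\},\qquad \max\{b^\T y : A^\T y+s=c,\ s\ge 0\},
\end{equation}
where $A\in\R^{m\times n}$ has full row rank and an optimal solution $(x^\star,y^\star,s^\star)$ exists. We measure the quality of a pair $(x,y)$ with $x\ge0$ by its KKT error
$$
\err(x,y):=\big\|\big(Ax-b,\ (A^\T y-c)^+,\ (c^\T x-b^\T y)^+\big)\big\|_2 .
$$

Interior-point methods reach error $\epsilon$ in about $\sqrt n\log(1/\epsilon)$ iterations, but each iteration involves a new matrix $AD^2A^\T$ with $D$ diagonal. Factoring these matrices, or maintaining their inverses, in general destroys any sparsity in $A$. Applegate, Hinder, Lu and Lubin~\cite{AHLL} set out to reach high accuracy with matrix-vector products alone. They proved that restarted primal-dual methods need $O(\kappa\log(1/\epsilon))$ products, where $\kappa$ is determined by the sharpness of the instance. This result underlies the solver PDLP~\cite{PDLP}. However, $\kappa$ is not bounded by any function of $m$ and $n$.

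The matching lower bound in~\cite{AHLL} concerns bilinear problems, that is, linear systems, and it holds only while the iteration count is below the dimension. Beyond that point conditioning stops mattering for linear systems, because the conjugate gradient method (CG) terminates after $O(m)$ products~\cite{HS}. To our knowledge, no comparable guarantee was available for LP. Running CG inside an interior-point method loses a factor $\sqrt n$. Reading off $A$ and calling a dense solver costs at least as much as multiplying dense matrices. We show that neither loss is necessary.

Fix $\epsilon\in(0,1/2)$, let $R\ge1$ be an upper bound on the Euclidean norms of $b$, $c$, $A\one$, $x^\star$ and $s^\star$, and put $L:=\log(nR/\epsilon)$.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that returns $(x,y)$ with $x\ge0$ and $\err(x,y)\le\epsilon$, and accesses $A$ only through products of $A$ and $A^\T$ with vectors. In expectation it uses $\tO(mL)$ such products and $\tO(n^2L)$ other operations. It stores $\tO(n^{3/2})$ numbers.
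\end{theorem}

The total cost is thus $\tO((m\nnz(A)+n^2)L)$. When $n=O(m)$, this is the cost of a single run of CG, up to logarithmic factors.

\paragraph{Contributions}
\begin{itemize}
\item We show that $O(L)$ factorizations and $\tO(\sqrt n L)$ solves, with $\tO(n^2L)$ further operations, suffice for any LP (Theorem~\ref{thm:few}). Thus the $\sqrt n$ bound of interior-point methods can be attained with a matrix that changes only at restarts.
\item We replace the factorizations by matrix-vector products, which gives Theorem~\ref{thm:main}. To our knowledge, this is the first high-accuracy algorithm for general sparse LP with a nearly quadratic operation count.
\item We solve dense LPs in $n^{\omega+o(1)}L$ operations for every possible value of $\omega$ (Corollary~\ref{cor:dense}). This removes the terms $n^{2.5-\alpha/2}$ and $n^{2+1/18}$ from the bound of~\cite{JSWZ}, where $\alpha$ is the dual exponent of matrix multiplication.
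\end{itemize}

The method rests on the following ideas.

\paragraph{Rescaling in place of sharpness.} At each restart we rescale the variables using the current interior point. Reducing the gap by a constant factor then amounts to finding a nearly nonnegative point in an affine space. A nonnegative point of $\ell_1$ norm $O(n)$ exists there, and a constant violation in each coordinate is allowed. Both facts hold for every LP.

\paragraph{Few projections onto a fixed subspace.} The point we seek may have Euclidean norm of order $n$, so a standard first-order method needs of order $n$ projections onto the affine space. We save a factor $n^{1/4}$ twice. First, we discount a coordinate in the metric whenever it becomes large. This happens only $\tO(\sqrt n)$ times, and it reduces the effective distance to $\tO(n^{3/4})$. Second, we take long proximal steps. Each is computed with $O(\log n)$ projections, with the help of one random sketch that serves all steps.

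\paragraph{Cheap repeated solves.} After preprocessing that costs about one run of CG, a block Krylov representation solves each further system with the same matrix using $O(m/\sqrt n+1)$ products. So $\tO(\sqrt n)$ solves cost about as much as the first one.

\paragraph{Notation and model}
We write $\one$ for the all-ones vector, $e_i$ for a unit vector, $\|z\|_M^2=z^\T Mz$, and $\KL$ for relative entropy. The notation $\tO$ hides powers of $\log n$, and $C$ denotes absolute constants that may differ between occurrences. An \emph{operation} is an exact arithmetic operation, comparison, square root, exponential or logarithm of real numbers, or a draw of a uniform or Gaussian random variable. Section~\ref{sec:comparison} discusses the limits of this model.

Section~\ref{sec:restart} reduces one restart to a feasibility problem. Section~\ref{sec:ppm} solves that problem by a proximal point method, and Sections~\ref{sec:prox} and~\ref{sec:krylov} implement the proximal steps and the projections. Section~\ref{sec:complexity} assembles the complexity bounds.

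\subsection{Related Literature}

\textbf{First-order methods for LP.} The analysis of~\cite{AHLL} has been specialized to totally unimodular matrices~\cite{Hinder}, and the method of~\cite{CHTV} depends polynomially on a circuit imbalance measure of $A$. The closest precedent for our restarts is the work of Xiong and Freund~\cite{XF}. They bound the performance of restarted PDHG by the geometry of level sets, and improve this geometry by rescaling with the barrier Hessian at a central point. Alternating a first-order procedure with rescaling is also the principle of Chubanov's method~\cite{Chubanov}.

\textbf{Worst-case complexity of LP.} Inverse maintenance gives $\tO(\sqrt m(\nnz(A)+m^2)L)$ operations~\cite{LS} and $\tO((mn+m^{2.5})L)$ operations~\cite{BLL}. For $m=\Theta(n)$, the line of work started by Cohen, Lee and Song~\cite{CLS,Brand,JSWZ} gives $(n^\omega+n^{2.5-\alpha/2}+n^{2+1/18})n^{o(1)}L$. This bound does not improve when $A$ is sparse. The bound $\omega\le9/4$ was recently announced in~\cite{OpenAI}.

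\textbf{Sparse linear systems.} The solver of Section~\ref{sec:krylov} is due to Eberly, Giesbrecht, Giorgi, Storjohann and Villard~\cite{EGGSV06,EGGSV07}. We include a short proof for real positive definite matrices. Peng and Vempala~\cite{PV} used block Krylov methods to solve sparse systems in fewer than $n^\omega$ bit operations, and~\cite{GPV} studies the bit complexity of related optimization algorithms.

\textbf{Matrix games and sketching.} Carmon, Jin, Sidford and Tian~\cite{CJST19,CJST20} combine proximal outer steps with variance-reduced inner steps. Karmarkar, O'Carroll and Sidford~\cite{KOS} save matrix-vector products in games by building low-rank models of the matrix. Our inner solver combines the loopless SVRG method~\cite{JZ,KHR} with the iterative Hessian sketch~\cite{PW}. Our outer method is a damped proximal point method~\cite{Rockafellar} with exponential multipliers~\cite{TB}, and its reweighting rule is in the spirit of width reduction~\cite{CKMST}.

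\section{Restarts with rescaling}\label{sec:restart}

Our restart points lie in a wide neighborhood of the central path.

\begin{definition}
A feasible triple $(x,y,s)$ for \eqref{eq:lp} is \emph{$\mu$-centered}, where $\mu>0$, if $x_is_i\ge\mu$ for all $i$ and $x^\T s\le16n\mu$.
\end{definition}

Between two restarts we solve a problem of the following kind.

\begin{definition}\label{def:bounded}
Let $h\ge8$ and $N\le h^2$. An \emph{$h$-bounded feasibility problem} is given by a subspace $W\subseteq\R^N$ and a point $z^0$ with $\|z^0\|_2\le h$, such that $\Aff:=z^0+W$ contains a point $\zs\ge0$ with $\|\zs\|_1\le h^2$. A \emph{solution} is any $z\in\Aff$ with $z\ge-\one$. We write $P$ for the orthogonal projector onto $W$.
\end{definition}

Given a $\mu$-centered triple, define
$$
D:=\diag\big(\sqrt{x_i/s_i}\big),\qquad v_i:=\sqrt{x_is_i/\mu},\qquad \Pi:=DA^\T(AD^2A^\T)^{-1}AD .
$$
Then $v\ge\one$ and $n\le\|v\|_2^2\le16n$. For $t\in\R^n$ let $\hat x(t):=v+(I-\Pi)t$ and $\hat s(t):=v+\Pi t$, and put
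$$
x(t):=\sqrt\mu\,D\hat x(t),\qquad s(t):=\sqrt\mu\,D^{-1}\hat s(t),\qquad y(t):=y-\sqrt\mu\,(AD^2A^\T)^{-1}ADt .
$$
Since $\Pi$ and $I-\Pi$ project onto the range of $DA^\T$ and the kernel of $AD$, these triples are exactly the solutions of the equality constraints in \eqref{eq:lp}. Moreover,
\begin{equation}\label{eq:gap}
\hat x(t)+\hat s(t)=2v+t,\qquad \hat x(t)^\T\hat s(t)=\|v\|_2^2+v^\T t .
\end{equation}
Define an affine map into $\R^{3n+1}$ by
\begin{equation}\label{eq:z}
z(t):=4\left(\hat x(t),\ \ \hat s(t),\ \ 2v+t-4\cdot\one,\ \ \frac{4n-\|v\|_2^2-v^\T t}{\|v\|_2}\right).
\end{equation}

\begin{lemma}\label{lem:restart}
Let $\Aff=\{z(t):t\in\R^n\}$ and $z^0=z(0)$.
\begin{enumerate}[label=\roman*.]
\item This is an $h$-bounded feasibility problem with $h=41\sqrt n$.
\item A product with $P$ costs two products with $\Pi$ and $O(n)$ operations.
\item If $z(t)\ge-\one$, then $(x(t/2),y(t/2),s(t/2))$ is $(2\mu/3)$-centered.
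\end{enumerate}
\end{lemma}

\begin{proof}
For i, note that the LP is strictly primal and dual feasible, so its central path exists~\cite{Wright}. Hence there is $t^\star$ such that $\hat x=\hat x(t^\star)$ and $\hat s=\hat s(t^\star)$ are positive with $\hat x_i\hat s_i=4$ for all $i$. Then $\hat x_i+\hat s_i\ge4$. By \eqref{eq:gap}, $\zs:=z(t^\star)$ is nonnegative and its last coordinate is zero. Also
$$
\one^\T(\hat x+\hat s)\le v^\T(2v+t^\star)=\|v\|_2^2+4n\le20n,
$$
so $\|\zs\|_1\le160n$. Finally, $(2v_i-4)^2\le4v_i^2$ and $\big|4n/\|v\|_2-\|v\|_2\big|\le3\sqrt n$. Therefore $\|z^0\|_2^2\le16(6\cdot16n+9n)\le41^2n$.

For ii, $W$ is the range of $B:t\mapsto((I-\Pi)t,\Pi t,t,-v^\T t/\|v\|_2)$. The matrix $B^\T B=2I+vv^\T/\|v\|_2^2$ has an explicit inverse, and $P=B(B^\T B)^{-1}B^\T$.

For iii, $z(t)\ge-\one$ means that $\hat x_i(t),\hat s_i(t)\ge-1/4$, that $\hat x_i(t)+\hat s_i(t)\ge15/4$, and that $\hat x(t)^\T\hat s(t)\le4n+\|v\|_2/4\le5n$. These quantities are affine in $t$ by \eqref{eq:gap}. Averaging with their values at zero, we obtain at $t/2$
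$$
\hat x_i,\hat s_i\ge\tfrac38,\qquad \hat x_i+\hat s_i\ge\tfrac{23}{8},\qquad \hat x^\T\hat s\le\tfrac{21}{2}n\le\tfrac23\cdot16n .
$$
The first two bounds give $\hat x_i\hat s_i\ge\frac38\cdot\frac{20}{8}\ge\frac23$.
\end{proof}

\section{A proximal point method for bounded feasibility problems}\label{sec:ppm}

Fix an $h$-bounded feasibility problem and put $\ell:=3\log_2h+7$, so that $\ell\le2h$. The method maintains an iterate $z\in\Aff$, a running sum $u\in\R^N$, and weights $w_i\in\{1,2,4,\dots\}$.

\subsection{The metric and the proximal step}

Let $B$ be any matrix whose columns form a basis of $W$, and define
$$
M:=\diag(1/w_i),\qquad K:=B(B^\T MB)^{-1}B^\T .
$$
Then $M^{1/2}KM^{1/2}$ is an orthogonal projector, and $K=P$ when $w=\one$. For all $\lambda\in\R^N$ and $d\in W$ we have
\begin{equation}\label{eq:K}
K\lambda\in W,\qquad d^\T MK\lambda=d^\T\lambda,\qquad \|K\lambda\|_M=\|\lambda\|_K,\qquad K_{ii}\le w_i .
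\end{equation}
Doubling $w_i$ subtracts $e_ie_i^\T/(2w_i)$ from $M$. By the Sherman--Morrison formula, it replaces $K$ by
\begin{equation}\label{eq:update}
K+\frac{(Ke_i)(Ke_i)^\T}{2w_i-K_{ii}} .
\end{equation}

We keep the running sum nonnegative by means of the convex penalty
$$
\Psi(u):=h^3\log\Big(1+\sum_{i=1}^Ne^{\theta_i(u)}\Big),\qquad \theta_i(u):=\ell-2\log h-a_iu_i,\qquad a_i:=\frac{\ell}{hw_i}.
$$
The proximal step minimizes $\frac12\|z'-z\|_M^2+\Psi(u+z')$ over $z'\in\Aff$. We compute it through its dual. Let $\Delta$ be the probability simplex on $\{0,\dots,N\}$, and let $E$ be the matrix with $E\pi=(a_i\pi_i)_{i=1}^N$. Set
$$
Q:=h^3E^\T KE,\qquad f:=-\big(0,\theta_1(u+z),\dots,\theta_N(u+z)\big),
$$
and let $\ps$ be the unique solution of
\begin{equation}\label{eq:dual}
\min_{\pi\in\Delta}\ \tfrac12\pi^\T Q\pi+f^\T\pi+\sum_{i=0}^N\pi_i\log\pi_i .
\end{equation}
Put $\lambda:=h^3E\ps$ and $z^+:=z+K\lambda$. The optimality condition of \eqref{eq:dual} states that $\ps_i$ is proportional to $\exp(-f_i-(Q\ps)_i)$. This expression equals $1$ for $i=0$ and $\exp\theta_i(u+z^+)$ for $i\ge1$. Therefore
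\begin{equation}\label{eq:lambda}
\lambda=-\nabla\Psi(u+z^+)\ge0 .
\end{equation}

Algorithm~\ref{alg:ppm} takes approximate steps of this kind. It shortens a step if some $z_i$ would exceed $2hw_i$, and then doubles $w_i$. The objects $M$, $K$, $E$ and $\Psi$ always refer to the current weights.

\begin{algorithm}[ht]
\SetAlgoLined
{\bf Input:} An $h$-bounded feasibility problem\;
$z\gets z^0$, $u\gets h\one$, $w\gets\one$, $T\gets0$\;
\While{$T<h$}{
 find $\hat\pi\in\Delta$ with $\|\hat\pi-\ps\|_1\le h^{-7}$\label{line:prox}\;
 $\hat z\gets z+h^3KE\hat\pi$\;
 $\gamma\gets\max\{\gamma'\in[0,1]:z+\gamma'(\hat z-z)\le2hw\}$\;
 \textbf{step.} $z\gets z+\gamma(\hat z-z)$, $u\gets u+\gamma\hat z$, $T\gets T+\gamma$\;
 \textbf{doublings.} for each $i$ with $z_i=2hw_i$, set $w_i\gets2w_i$\;
}
{\bf Output:} $\bar z=(u-h\one)/T$.
\caption{Damped proximal point method with doubling weights}\label{alg:ppm}
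\end{algorithm}

\subsection{Convergence}

We analyze the algorithm using the energy
$$
\En(z,u):=\Phi(z)+\Psi(u),\qquad \Phi(z):=\tfrac12\|z-\zs\|_M^2-\tfrac12\|\zs\|_M^2=\sum_{i=1}^N\frac{z_i^2/2-z_i\zs_i}{w_i}.
$$
The squared distance to $\zs$ can be of order $h^4$. In contrast, $\Phi$ is bounded below by $-2h\|\zs\|_1\ge-2h^3$ as long as $z\le2hw$.

\begin{lemma}\label{lem:step}
If $\En\le h^3\ell$ before a step, then the step increases $\En$ by at most $1$.
\end{lemma}

\begin{proof}
By convexity, \eqref{eq:K} and \eqref{eq:lambda},
\begin{align*}
\Phi(z^+)-\Phi(z)&\le(z^+-\zs)^\T MK\lambda=\lambda^\T(z^+-\zs),\\
\Psi(u+z^+)-\Psi(u)&\le\nabla\Psi(u+z^+)^\T z^+=-\lambda^\T z^+ .
\end{align*}
Since $\lambda^\T\zs\ge0$, adding these gives $\En(z^+,u+z^+)\le\En(z,u)$.

Next we account for the error in $\hat\pi$. Since $a_i\sqrt{w_i}\le\ell/h$, \eqref{eq:K} gives
$$
\delta:=\|\hat z-z^+\|_M=h^3\|E(\hat\pi-\ps)\|_K\le h^2\ell\,\|\hat\pi-\ps\|_1\le2h^{-4}.
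$$
As $\Psi\ge0$, we have $\Phi(z^+)\le h^3\ell$, and so $\|z^+-\zs\|_M^2\le2h^3\ell+h^4\le9h^4$. Replacing $z^+$ by $\hat z$ therefore changes $\Phi$ by at most $3h^2\delta+\delta^2/2$. It changes $\Psi$ by at most $h^3\max_ia_i|\hat z_i-z_i^+|\le h^2\ell\delta$. The sum of these bounds is at most $3h^3\delta\le1$, so $\En(\hat z,u+\hat z)\le\En(z,u)+1$.

The new state is a convex combination of $(z,u)$ and $(\hat z,u+\hat z)$, and $\En$ is convex.
\end{proof}

\begin{lemma}\label{lem:double}
Suppose $u\ge z$. A doubling of coordinate $i$ from $w_i$ to $2w_i$ changes $\En$ by at most $h-h^2/2+h\zs_i$ if $w_i<2h$, and by at most $h-h^2/2$ otherwise.
\end{lemma}

\begin{proof}
Since $z_i=2hw_i$, the change in $\Phi$ is
$$
-\frac{z_i^2/2-z_i\zs_i}{2w_i}=h\zs_i-h^2w_i .
$$
This is always at most $h\zs_i-h^2/2$. If $w_i\ge2h$, it is at most $-h^2/2$, because $h\zs_i\le h^3\le h^2w_i/2$.

Since $u_i\ge z_i=2hw_i$, the new value of $a_iu_i$ is at least $\ell$, and the new value of $e^{\theta_i(u)}$ is at most $h^{-2}$. Hence $\Psi$ increases by at most $h^3\cdot h^{-2}=h$.
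\end{proof}

\begin{theorem}\label{thm:ppm}
Algorithm~\ref{alg:ppm} returns a solution after at most $4h\ell$ doublings and $6h\ell$ steps.
\end{theorem}

\begin{proof}
Let $J$ be the number of doublings so far. We show by induction that, initially and after every step and every doubling,
\begin{equation}\label{eq:inv}
z\le2hw,\qquad u\ge z,\qquad \En\le h^3(\log_2h+5)-Jh^2/4 .
\end{equation}

We first draw two consequences of \eqref{eq:inv}. The first inequality gives $\Phi\ge-2h^3$, so
$$
\Psi(u)+Jh^2/4\le h^3(\log_2h+7).
$$
This shows that $J\le4h\ell$. It also shows that $\theta_i(u)\le\Psi(u)/h^3\le\log_2h+7$. By the definition of $\ell$, this means $a_iu_i\ge2\log_2h-2\log h\ge0$. Thus \eqref{eq:inv} implies $u\ge0$.

Initially $|z_i|\le h=u_i$, $\Phi\le h^2/2+h^3$, and $\Psi=h^3\log(1+N/h^2)\le h^3\log2$. So $\En\le2h^3$ and \eqref{eq:inv} holds.

The first inequality in \eqref{eq:inv} is preserved by the choice of $\gamma$. A doubling does not change $u-z$, and a step replaces it by $(1-\gamma)(u-z)+\gamma u\ge0$. So the second inequality is preserved.

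For the third, we add up Lemmas~\ref{lem:step} and~\ref{lem:double} over all events so far. Their hypotheses hold by induction. At most $\lceil h\rceil$ steps have $\gamma=1$, and every other step is followed by a doubling. Hence there have been at most $h+2+J$ steps. Each coordinate is doubled at most $\log_2h+2$ times while its weight is below $2h$. Therefore
$$
\En\le2h^3+(h+2+J)+J(h-h^2/2)+(\log_2h+2)\,h\|\zs\|_1\le h^3(\log_2h+5)-Jh^2/4,
$$
where the last inequality uses $h\ge8$. This completes the induction, and the number of steps is at most $h+2+4h\ell\le6h\ell$.

Finally, $\bar z$ is a convex combination of the points $\hat z$, so it lies in $\Aff$. Since $u\ge0$ and $T\ge h$, we have $\bar z\ge-\one$.
\end{proof}

\section{Efficient computation of the proximal steps}\label{sec:prox}

This section implements Line~\ref{line:prox} of Algorithm~\ref{alg:ppm} with $O(\ell)$ products with $P$. By \eqref{eq:update}, we can maintain $K=P+GG^\T$, where $G$ is stored explicitly and gains one column per doubling. Thus $G$ has at most $4h\ell$ columns. A product with $K$ or $Q$, or an update of $G$, costs one product with $P$ and $O(h^3\ell)$ operations.

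\subsection{One sketch for all steps}

We use the matrix deviation inequality.

\begin{fact}[{\cite[Theorem 9.1.1]{Vershynin}}]\label{fact:dev}
Let $\Gamma\in\R^{k\times N}$ and $g\in\R^N$ have independent standard Gaussian entries. For every bounded $\mathcal T\subset\R^N$,
$$
\E\sup_{\xi\in\mathcal T}\Big|\|\Gamma\xi\|_2-\sqrt k\|\xi\|_2\Big|\le C\,\E\sup_{\xi\in\mathcal T}|g^\T\xi| .
$$
\end{fact}

Before running Algorithm~\ref{alg:ppm}, we draw independent standard Gaussian vectors $g_1,\dots,g_k$ and store $p_j:=Pg_j$. Let $\tilde P:=\frac1k\sum_jp_jp_j^\T$.

\begin{lemma}\label{lem:sketch}
For a suitable $k=O(h\ell^3)$, the following hold with probability at least $0.9$: $\|p_j\|_\infty\le C\sqrt\ell$ for all $j$, and
\begin{equation}\label{eq:sketch}
|\xi^\T(\tilde P-P)\xi|\le\frac1{128}\Big(\xi^\T P\xi+\frac{\|\xi\|_1^2}{h\ell^2}\Big)\qquad\text{for all }\xi\in\R^N .
\end{equation}
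\end{lemma}

\begin{proof}
The entries of $p_j$ are centered Gaussians of variance at most one, so a union bound gives the first claim.

For the second, let $\Gamma$ have rows $g_j^\T$, and let $\mathcal T=\{P\xi:\|P\xi\|_2\le1,\ \|\xi\|_1\le\sqrt h\,\ell\}$. The right side in Fact~\ref{fact:dev} is at most $C\sqrt h\,\ell\,\E\|Pg\|_\infty=O(\sqrt{h\ell^3})$. Take $k$ to be a large multiple of $h\ell^3$. By Markov's inequality, the supremum on the left is at most $\sqrt k/400$ with probability at least $0.95$. In that case
$$
|\xi^\T(\tilde P-P)\xi|=\big|\|\Gamma P\xi\|_2^2/k-\|P\xi\|_2^2\big|\le1/128\qquad\text{whenever }P\xi\in\mathcal T .
$$
Inequality \eqref{eq:sketch} follows by homogeneity.
\end{proof}

The event in Lemma~\ref{lem:sketch} does not involve the state of the algorithm, so the sketch can be reused adaptively. We condition on this event in the next two lemmas. For $d\in\R^{N+1}$, define the norm $|d|:=(d^\T Qd+\|d\|_1^2)^{1/2}$.

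\begin{lemma}\label{lem:sample}
There is $\beta\ge1$ with $\beta^2=O(h\ell^3)$ such that the following holds at every step. After $O(h^3\ell^2)$ expected operations, we can draw independent copies of a random vector $r\in\R^{N+1}$, at cost $O(N)$ each, such that $\|r\|_\infty\le\beta$, $\max_iQ_{ii}\le\beta^2$, and $\tilde Q:=\E rr^\T$ satisfies
\begin{equation}\label{eq:bias}
\big|d^\T(\tilde Q-Q)d'\big|\le\tfrac1{64}|d|\,|d'|\qquad\text{for all }d,d' .
\end{equation}
\end{lemma}

\begin{proof}
Pad $G$ with zero columns until it has $k'$ columns, where $k'=O(h\ell)$ is a power of two. Multiply its columns by independent random signs, and then multiply on the right by the $\pm1$ Walsh--Hadamard matrix. This takes $O(Nk'\log k')$ operations, and the result $\tilde G$ satisfies $\tilde G\tilde G^\T/k'=GG^\T$.

Row $i$ of $G$ has squared norm at most $K_{ii}\le w_i$. By Hoeffding's inequality, with probability at least $1/2$ we have $|\tilde G_{ij}|\le C\sqrt{w_i\ell}$ for all $i$ and $j$. We redraw the signs until this holds.

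Let $p$ be a uniformly random $p_j$ with probability $1/2$, and a uniformly random column of $\tilde G$ otherwise. Put $r:=\sqrt{2h^3}\,E^\T p$. Since $h^3a_i^2w_i\le h\ell^2$, we have $\|r\|_\infty^2=O(h\ell^3)$ and $Q_{ii}\le h\ell^2$.

Moreover, $\tilde Q-Q=h^3E^\T(\tilde P-P)E$. The vector $\xi=h^{3/2}Ed$ satisfies $\xi^\T P\xi\le d^\T Qd$ and $\|\xi\|_1^2\le h\ell^2\|d\|_1^2$. So \eqref{eq:sketch} bounds $d^\T(\tilde Q-Q)d$ in absolute value by $|d|^2/128$. For $|d|=|d'|=1$, polarization and $|d\pm d'|\le2$ give \eqref{eq:bias}. The general case follows by scaling.
\end{proof}

\subsection{A variance-reduced inner solver}

We solve \eqref{eq:dual} by the following iteration, with step size $\eta:=1/(512\beta^2)$. It keeps an iterate $\pi^t$ and a reference point $\rho^t$, both initially uniform. Draw $r$ as in Lemma~\ref{lem:sample}, and set
\begin{equation}\label{eq:inner}
g^t:=f+Q\rho^t+rr^\T(\pi^t-\rho^t),\qquad \pi_i^{t+1}\propto\exp\Big(\frac{\log\pi_i^t-\eta g_i^t}{1+\eta}\Big).
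\end{equation}
Independently, set $\rho^{t+1}:=\pi^t$ with probability $\eta$, and $\rho^{t+1}:=\rho^t$ otherwise. An iteration costs $O(N)$ operations, plus one product with $Q$ whenever the reference point changes.

\begin{lemma}\label{lem:inner}
For all $t\ge0$, $\ \E\|\pi^t-\ps\|_1^2\le2(1-\eta/4)^t\big(2\log(N+1)+\beta^2\big)$.
\end{lemma}

\begin{proof}
Write $d=\pi^t-\ps$, $d'=\rho^t-\ps$, $V_t=\KL(\ps\|\pi^t)$, and
$$
\zeta:=g^t-(f+Q\ps)=Qd'+rr^\T(d-d').
$$
Recall that $\log\ps+f+Q\ps$ is a multiple of $\one$. So $\pi^{t+1}$ minimizes
$$
F(\pi):=\eta\zeta^\T\pi+\eta\KL(\pi\|\ps)+\KL(\pi\|\pi^t)
$$
over $\Delta$. Since $F$ is $(1+\eta)\sum_i\pi_i\log\pi_i$ plus a linear function, $F(\ps)-F(\pi^{t+1})=(1+\eta)V_{t+1}$. Pinsker's inequality and then Young's inequality give
\begin{equation}\label{eq:three}
(1+\eta)V_{t+1}\le V_t+\eta\zeta^\T(\ps-\pi^{t+1})-\tfrac12\|\pi^{t+1}-\pi^t\|_1^2\le V_t-\eta\zeta^\T d+\tfrac{\eta^2}{2}\|\zeta\|_\infty^2 .
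\end{equation}

Now take expectations conditional on $(\pi^t,\rho^t)$. We have $\E\zeta=Qd+(\tilde Q-Q)(d-d')$. By Lemma~\ref{lem:sample},
\begin{align*}
\E\zeta^\T d&\ge d^\T Qd-\tfrac3{128}\big(|d|^2+|d'|^2\big),\\
\E\|\zeta\|_\infty^2&\le2\beta^2\|d'\|_Q^2+2\beta^2\|d-d'\|_{\tilde Q}^2\le8\beta^2\big(|d|^2+|d'|^2\big).
\end{align*}
Pinsker's inequality also gives $d^\T Qd\ge\frac14|d|^2-\frac12V_t$. Substituting these bounds into \eqref{eq:three} yields
$$
(1+\eta)\,\E V_{t+1}\le(1+\tfrac\eta2)V_t-\tfrac{7\eta}{32}|d|^2+\tfrac{\eta}{32}|d'|^2 .
$$
Let $Z_t:=(1+\eta)V_t+\frac18|\rho^t-\ps|^2$. Since $\E|\rho^{t+1}-\ps|^2=(1-\eta)|d'|^2+\eta|d|^2$, we obtain
$$
\E Z_{t+1}\le(1+\tfrac\eta2)V_t+\tfrac18\big(1-\tfrac{3\eta}4\big)|d'|^2\le(1-\tfrac\eta4)Z_t .
$$
The claim follows from $Z_0\le2\log(N+1)+\beta^2$ and $\|\pi^t-\ps\|_1^2\le2Z_t$.
\end{proof}

\begin{theorem}\label{thm:feas}
A solution of an $h$-bounded feasibility problem can be found with $O(h\log^3h)$ products with $P$ and $O(h^4\log^5h)$ other operations in expectation, storing $O(h^3\log^3h)$ numbers.
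\end{theorem}

\begin{proof}
Draw the sketch and run Algorithm~\ref{alg:ppm}, aborting if more than $4h\ell$ doublings are requested. The run then has at most $6h\ell$ steps, whatever the random outcomes.

In each step, run \eqref{eq:inner} for $O(\beta^2\ell)=O(h\ell^4)$ iterations, enough to make the bound in Lemma~\ref{lem:inner} at most $h^{-18}$. In expectation this takes $O(\ell)$ products with $Q$ and $O(h^3\ell^4)$ operations. Together with the $k$ products for the sketch, one run stays within the stated bounds.

On the event of Lemma~\ref{lem:sketch}, Markov's inequality shows that each step misses the accuracy of Line~\ref{line:prox} with probability at most $h^{-4}$. By Theorem~\ref{thm:ppm}, the run succeeds with probability at least $0.9-6\ell h^{-3}>1/2$. The output of a completed run always lies in $\Aff$. So we test whether $\bar z\ge-\one$, and repeat the run until the test is passed.
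\end{proof}

\section{Efficient computation of the projections}\label{sec:krylov}

All projections between two restarts involve the same positive definite matrix $H=AD^2A^\T$. We use the block Krylov representation of~\cite{EGGSV06,EGGSV07} to share work among them. It relies on a standard fact about structured matrices, which needs the FFT but only classical matrix multiplication.

\begin{fact}[\cite{LCC,GJV}; see also \cite{EGGSV06}]\label{fact:hankel}
Consider a nonsingular block Hankel matrix made of $\tau\times\tau$ blocks of size $\nu\times\nu$. Up to logarithmic factors, a representation of its inverse can be computed in $O(\nu^3\tau)$ operations and $O(\nu^2\tau)$ space. Given this representation, the inverse can be applied to a vector in $O(\nu^2\tau)$ operations, again up to logarithmic factors.
\end{fact}

\begin{lemma}\label{lem:krylov}
Let $H$ be symmetric positive definite of order $\nu\tau$, and let $U\in\R^{\nu\tau\times\nu}$ consist of $\tau$ stacked identity matrices. Let $\Sigma$ be diagonal with independent entries uniform on $[1,2]$, and put $\bar H=\Sigma H\Sigma$. Then $\Kry:=[U,\bar HU,\dots,\bar H^{\tau-1}U]$ is almost surely nonsingular.
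\end{lemma}

\begin{proof}
The determinant of $\Kry$ is a polynomial in the entries of $\Sigma$, so it suffices to find one diagonal matrix for which it is nonzero. Take $\Sigma_{ii}=\delta^i$ and let $\delta\to0^+$.

By the Courant--Fischer theorem, the $i$th largest eigenvalue of $\bar H$ is $\lambda_i=\Theta(\delta^{2i})$. Let $q$ be a corresponding unit eigenvector. The identity $q^\T\bar Hq=\lambda_i$ forces $q_j\to0$ for $j<i$, and $q^\T\bar H^{-1}q=1/\lambda_i$ forces $q_j\to0$ for $j>i$. With suitable signs, the orthogonal eigenvector matrix $X$ therefore tends to $I$.

Laplace expansion along the $\tau$ blocks of columns gives
$$
\det(X^\T\Kry)=\sum_{(I_0,\dots,I_{\tau-1})}\pm\prod_{j=0}^{\tau-1}\Big(\det\big((X^\T U)_{I_j}\big)\prod_{i\in I_j}\lambda_i^{\,j}\Big),
$$
where the sum is over ordered partitions of the rows into sets of size $\nu$. The determinants on the right are bounded. The product of eigenvalues has the lowest order in $\delta$ for exactly one partition, namely $I_{\tau-1}=\{1,\dots,\nu\}$, $I_{\tau-2}=\{\nu+1,\dots,2\nu\}$, and so on. For this partition all the determinants tend to $1$. Hence the sum is nonzero for small $\delta$.
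\end{proof}

\begin{proposition}\label{prop:solve}
Let $H\in\R^{m\times m}$ be symmetric positive definite, with $m\le n$. After $O(m+\sqrt n)$ products with $H$ and $\tO(n^2)$ operations, each linear system with matrix $H$ can be solved exactly with $O(m/\sqrt n+1)$ products and $\tO(n^{3/2})$ operations. The storage is $\tO(n^{3/2})$.
\end{proposition}

\begin{proof}
Take $\nu=\lceil\sqrt n\rceil$ and $\tau=\lceil m/\nu\rceil$, and pad $H$ with an identity block to order $\nu\tau$. By Lemma~\ref{lem:krylov}, almost surely
$$
H^{-1}=\Sigma\,\Kry\,(\Kry^\T\bar H\Kry)^{-1}\Kry^\T\Sigma .
$$
The matrix $\Kry^\T\bar H\Kry$ is block Hankel, with blocks $U^\T\bar H^jU$ for $1\le j\le2\tau-1$. We compute these blocks one column of $U$ at a time, using $O(\nu\tau)$ products, and then apply Fact~\ref{fact:hankel}.

The matrix $\Kry$ is never stored. A product with $U$ or $U^\T$ costs $O(\nu\tau)$ operations. Hence a product with $\Kry^\T$, or with $\Kry$ by Horner's rule, costs $\tau-1$ products with $H$ and $O(\nu\tau^2)$ operations.
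\end{proof}

\section{Complexity bounds for linear programming}\label{sec:complexity}

\subsection{The restarted method}

A classical augmentation~\cite{KMY} provides a centered starting point. We prove the form we need in Appendix~\ref{app:start}.

\begin{lemma}\label{lem:start}
By appending one row and two columns to $A$, one obtains a standard form LP with full row rank and an explicit $R^2$-centered triple. Any feasible triple for this LP with duality gap $g$ restricts to a pair $(x,y)$ for \eqref{eq:lp} with $x\ge0$ and $\err(x,y)\le3g$.
\end{lemma}

\begin{algorithm}[ht]
\SetAlgoLined
{\bf Input:} The LP \eqref{eq:lp}, the bound $R$, and the accuracy $\epsilon$\;
form the augmented LP and the triple $(x,y,s)$ of Lemma~\ref{lem:start}, and set $\mu\gets R^2$\;
\While{$48(n+2)\mu>\epsilon$}{
 \textbf{rescale.} form the feasibility problem \eqref{eq:z} for the augmented LP\;
 find a solution $z(t)$ by Theorem~\ref{thm:feas}, and read $t$ from its third block\;
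 \textbf{restart.} $(x,y,s)\gets(x(t/2),y(t/2),s(t/2))$, $\mu\gets2\mu/3$\;
}
{\bf Output:} the restriction of $(x,y)$ to the original variables.
\caption{Restarted method with rescaling}\label{alg:restart}
\end{algorithm}

\begin{theorem}\label{thm:few}
Algorithm~\ref{alg:restart} returns $(x,y)$ with $x\ge0$ and $\err(x,y)\le\epsilon$ after $O(L)$ restarts. Let $\bar A$ be the augmented matrix. In expectation, each restart uses
\begin{enumerate}[label=\roman*.]
\item $O(\sqrt n\log^3n)$ linear solves, all with the same matrix $\bar AD^2\bar A^\T$;
\item $O(\sqrt n\log^3n)$ products with $A$ and $A^\T$, and $O(n^2\log^5n)$ other operations.
\end{enumerate}
Apart from the linear solver, the algorithm stores $O(n^{3/2}\log^3n)$ numbers.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:restart}.iii, the current triple is always $\mu$-centered. At termination its gap is at most $16(n+2)\mu\le\epsilon/3$, and Lemma~\ref{lem:start} applies. The costs follow from Theorem~\ref{thm:feas} with $h=41\sqrt{n+2}$, together with Lemma~\ref{lem:restart}.ii.
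\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Implement the solves in Theorem~\ref{thm:few} by Proposition~\ref{prop:solve}. Each restart then uses
$$
O(m+\sqrt n)+\tO(\sqrt n)\cdot O(m/\sqrt n+1)=\tO(m+\sqrt n)
$$
products with $A$ and $A^\T$, and $\tO(n^2)$ other operations. This proves the theorem when $m\ge\sqrt n$.

If $m<\sqrt n$, first read off $A$ with $m$ products. It occupies at most $n^{3/2}$ numbers, and each of the $\tO(\sqrt n)$ products in a restart then costs $O(n^{3/2})$ operations.
\end{proof}

\begin{remark}
The bound $R$ need not be known. The starting triple in Appendix~\ref{app:start} is centered for every $R\ge1$, and $\err(x,y)$ can be evaluated. So one can start from $R=2$ and square $R$ after each failure, which changes the total cost by a constant factor.
\end{remark}

\subsection{Dense problems}

If $P$ is available entry by entry, a bounded feasibility problem can be solved directly by the following result.

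\begin{fact}[\cite{CJST20}]\label{fact:game}
Let $\Gamma$ be an explicit matrix whose rows and columns have Euclidean norm at most $\Lambda$. A pair of mixed strategies for the game $\min_p\max_qq^\T\Gamma p$ with expected duality gap at most $\delta$ can be computed in $O(\nnz(\Gamma)+\Lambda^2/\delta^2)$ operations, up to logarithmic factors.
\end{fact}

\begin{corollary}\label{cor:dense}
For any explicit $A$, a pair with $x\ge0$ and $\err(x,y)\le\epsilon$ can be found in $n^{\omega+o(1)}L$ expected operations.
\end{corollary}

\begin{proof}
At each restart of Algorithm~\ref{alg:restart}, compute $P^\perp:=I-P$ explicitly in $n^{\omega+o(1)}$ operations. With $d:=P^\perp z^0$, we have $\Aff=\{z:P^\perp z=d\}$ and $\|d\|_2\le h$. Let
$$
\Gamma:=[\,h^2P^\perp-d\one^\T,\ -d\,]\in\R^{N\times(N+1)} .
$$
Its rows and columns have norm at most $3h^2=O(n)$.

Let $p$ be a mixed strategy, and let $p'$ denote its first $N$ entries. Then $\Gamma p=h^2P^\perp p'-d$. The choice $p'=\zs/h^2$ shows that the value of the game is at most zero. By Fact~\ref{fact:game} with $\delta=1/2$ and Markov's inequality, we find $p$ with $\Gamma p\le\one$ in $\tO(n^2)$ expected operations. Then $z=h^2p'-\Gamma p$ satisfies $P^\perp z=d$ and $z\ge-\one$, so it is a solution.
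\end{proof}

\subsection{Comparison with other methods}\label{sec:comparison}

Table~\ref{tab:compare} compares Theorem~\ref{thm:main} with earlier bounds for sparse problems. Our bound also applies to dense matrices with a fast multiplication routine, such as Toeplitz matrices.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
Method & Operations & Storage\\
\midrule
Restarted PDHG~\cite{AHLL} & $n\kappa$, with $\kappa$ unbounded & $n$\\
Interior-point method with CG & $n^{5/2}$ & $n$\\
Inverse maintenance~\cite{LS,BLL} & $n^{5/2}$ & $n^2$ or more\\
Fast matrix multiplication~\cite{JSWZ} & $n^\omega+n^{2.5-\alpha/2}+n^{2+1/18}$ & $n^2$ or more\\
Theorem~\ref{thm:main} & $n^2$ & $n^{3/2}$\\
\midrule
CG for one linear system~\cite{HS} & $n^2$ & $n$\\
\bottomrule
\end{tabular}
\caption{Worst-case bounds for $m=\Theta(n)$ and $\nnz(A)=\tO(n)$. Factors $n^{o(1)}$ and $L$ are omitted.}
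\label{tab:compare}
\end{table}

A linear system $Hx=b$ of order $m$ is the LP with $A=[H,-H]$ and $c=0$. Randomized algorithms need $\Omega(m)$ products for such systems, even with polynomial condition number and inverse polynomial accuracy~\cite{BHSW}; see also~\cite{DEM}. So the number of products in Theorem~\ref{thm:main} is optimal up to logarithmic factors. We do not prove that the operation count is optimal. However, lowering the exponent $2$ for sparse LP would lower it for sparse linear systems as well.

Our results have three limitations.
\begin{itemize}
\item They count exact operations. The Krylov basis of Section~\ref{sec:krylov} can be very ill-conditioned, and we make no claim about bit complexity or floating point performance. A bound of $\tO(n^2)$ bit operations is open even for one sparse linear system~\cite{PV,LNY}. Theorem~\ref{thm:few} does not use this basis and allows any exact linear solver.
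\item The storage $\tO(n^{3/2})$ is below that of a dense factorization when $m=\Theta(n)$, but above the linear storage of PDHG.
\item When $n$ is much larger than $m$, the term $n^2$ dominates, and the bounds of~\cite{LS,BLL} can be better.
\end{itemize}

\appendix

\section{Proof of Lemma~\ref{lem:start}}\label{app:start}

\begin{proof}
Let $r_p:=b-RA\one$, $r_d:=R\one-c$, $B_1:=4nR^2$, and $B_2:=B_1+R\,r_d^\T\one$. Note that $B_2\ge B_1$. The augmented LP is
$$
\min\ c^\T x+B_1\xi\quad\text{s.t.}\quad Ax+r_p\xi=b,\quad r_d^\T x+\xi'=B_2,\quad (x,\xi,\xi')\ge0 .
$$
Its matrix has full row rank. Its dual is
$$
\max\ b^\T y+B_2y'\quad\text{s.t.}\quad A^\T y+r_dy'+s=c,\quad r_p^\T y+\sigma=B_1,\quad y'+\sigma'=0,\quad (s,\sigma,\sigma')\ge0 .
$$
The point
$$
(x,\xi,\xi')=(R\one,1,B_1),\qquad (y,y')=(0,-1),\qquad (s,\sigma,\sigma')=(R\one,B_1,1)
$$
is feasible. All its complementary products are at least $R^2$, and they sum to $9nR^2$. So it is $R^2$-centered.

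Extend $(x^\star,y^\star,s^\star)$ by $\xi=y'=\sigma'=0$. Using $b^\T y^\star=c^\T x^\star$ and $A^\T y^\star=c-s^\star$, the two remaining variables satisfy
\begin{align*}
\sigma^\star&=B_1-c^\T x^\star+R\one^\T(c-s^\star)\ge nR^2,\\
\xi'^\star&=B_1+(R\one-c)^\T(R\one-x^\star)\ge2nR^2 .
\end{align*}
This extension is therefore feasible and complementary.

Now take any feasible triple with gap $g$. A difference of primal feasible points is orthogonal to a difference of dual slack vectors. Comparing with the extension above gives
$$
x^\T s^\star+s^\T x^\star+\xi\sigma^\star+\sigma'\xi'^\star=g .
$$
All terms are nonnegative, so $\xi\le g/(nR^2)$ and $\sigma'\le g/(2nR^2)$. Since $\|r_p\|_2\le2R^2$ and $\|r_d\|_2\le2\sqrt nR$, we conclude that
\begin{align*}
\|Ax-b\|_2&=\xi\|r_p\|_2\le2g,\\
\|(A^\T y-c)^+\|_2&\le\sigma'\|r_d\|_2\le g,\\
c^\T x-b^\T y&=g-B_1\xi-B_2\sigma'\le g .
\end{align*}
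Hence $\err(x,y)\le\sqrt6\,g\le3g$.
\end{proof}

\end{document}
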